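# Sharp Bounds for MaxCut and Positive Discrepancy via Convexified Modularity Maximization

Claude

*Autonomous unpublished manuscript*

## Abstract

Every graph with $m$ edges has a cut of size $m/2$, and a disjoint union of cliques on $n$ vertices exceeds this by only $O(n)$. Räty, Sudakov and Tomon conjectured that a graph that is $\varepsilon$-far from all such unions has a cut of size $m/2+\Omega_\varepsilon(n^{5/4})$. They made parallel conjectures for the positive discrepancy and the second eigenvalue of graphs far from Turán graphs. This paper proves these conjectures, with no loss in the order of magnitude. They follow from one lower bound on generalized modularity that holds for every rank-one degree correction, which also gives sharp bounds on the Newman–Girvan modularity and the second eigenvalue of irregular graphs. The proof uses a penalized convex relaxation of modularity maximization and the structure of its dual certificate. The same certificate shows that a graph of average degree $d\ge1$ and density at most $1/2-\varepsilon$ has positive discrepancy $\Omega(\varepsilon^2d^{1/3}n)$.

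## 1 Introduction

How much better than a random split can the vertices of a graph be divided? For cuts, this question goes back to Edwards [14]. For dense subsets it goes back to Erdős, Goldberg, Pach and Spencer [15], and for bisections to Alon [2]. The extremal graphs are highly structured. Disjoint unions of cliques have almost no advantage in the MaxCut problem, and Turán graphs have almost no subset denser than average.

It is much harder to say what happens away from these examples. A dense random graph has an advantage of order $n^{3/2}$, but graphs built from equiangular lines have an advantage of only $O(n^{5/4})$. Räty, Sudakov and Tomon [20] conjectured that $n^{5/4}$ is the true order for all graphs far from the extremal ones, and that $n^{1/4}$ is the true order for the corresponding eigenvalue.

Spectral methods have come close. Zhang [22] and Jin, Milojević, Tomon and Zhang [18] obtained eigenvalue bounds $n^{1/4-o(1)}$, and polynomial improvements on the linear bound for cuts. Two losses separate these methods from the conjectures. The spectral recursion costs a factor $n^{o(1)}$, and rounding the standard semidefinite relaxation costs a factor $\log n$. Section 5 reviews this literature.

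In this paper we remove both losses. Our formulation resembles the convexified modularity maximization of Chen, Li and Xu [10]. They subtract a rank-one degree correction from the adjacency matrix and optimize over positive semidefinite matrices with unit diagonal. They then control the relaxation by Grothendieck's inequality and extract communities by clustering rows. Their goal is to recover communities planted in a random graph. We borrow the rank-one correction, apply a similar relaxation to a deterministic graph with *no* good partition, and cluster the rows of a factor of the *dual* solution.

Section 2 introduces the relaxation, and Section 3 states the results. Section 4 gives examples showing that the exponents are optimal. All proofs are in Section 7.

## 2 Problem setup and algorithms

This section expresses the quantities of interest as modularity objectives and describes the relaxation.

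Graphs are simple, with vertex set $[n]$. A graph $G$ has $m$ edges, density $p=m/\binom n2$, adjacency matrix $A$, eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ and complement $\overline G$. We write $J$ for the all-ones matrix, $\mathbf 1_U$ for the indicator vector of $U$, and $\circ$ for the entrywise product. The $i$-th row of a matrix $F$ is $F_i$, and $|F_i|$ is its Euclidean length.

### 2.1 Cuts, discrepancy and modularity

The *surplus* and the *positive discrepancy* of $G$ are

$$
\operatorname{sp}(G)=\operatorname{MaxCut}(G)-\frac m2,\qquad
\operatorname{disc}^+(G)=\max_{U\subseteq[n]}\Big(e(U)-p\binom{|U|}2\Big).
$$

If $m\ge1$ and $\mathbf d$ is the degree vector, the Newman–Girvan *modularity* is

$$
q^*(G)=\max_{\mathcal P}\frac1{2m}\sum_{U\in\mathcal P}\mathbf 1_U^\top\Big(A-\frac{\mathbf d\mathbf d^\top}{2m}\Big)\mathbf 1_U,
$$

where $\mathcal P$ ranges over partitions of $[n]$.

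A graph is *$\varepsilon$-far* from a class if at least $\varepsilon n^2$ edges must be added or deleted to reach the class. Let $\mathcal C$ be the class of complete multipartite graphs with any number of isolated vertices added. A *Turán graph* is a complete multipartite graph whose part sizes differ by at most one. Empty and complete graphs count as Turán graphs.

### 2.2 Generalized modularity maximization

For a symmetric matrix $B$ with zero diagonal, put

$$
Q(B)=\max_{x\in\{\pm1\}^n}x^\top Bx=\max_{x\in[-1,1]^n}x^\top Bx .
$$

The two maxima agree because the form is affine in each coordinate. In particular, passing to a principal submatrix cannot increase $Q$.

Given a degree correction $\theta\in\mathbb R^n$, let $B_\theta$ have zero diagonal and off-diagonal entries $A_{ij}-\theta_i\theta_j$. Write $Q_\theta(G)=Q(B_\theta)$. We use four choices of $\theta$, all with $|\theta|^2\le n$:

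$$
\theta=\mathbf 1:\qquad Q_\theta(G)=4\operatorname{sp}(\overline G); \tag{2.1}
$$

$$
\theta=\sqrt p\,\mathbf 1:\qquad Q_\theta(G)\le 8\operatorname{disc}^+(G); \tag{2.2}
$$

$$
\theta=\mathbf d/\sqrt{2m}:\qquad Q_\theta(G)\le 4m\,q^*(G)+n; \tag{2.3}
$$

$$
\theta=\sqrt{\lambda_1}\,v:\qquad Q_\theta(G)\le n\max(\lambda_2,0)+n. \tag{2.4}
$$

Here $v$ is a unit top eigenvector of $A$.

Identity (2.1) is the usual quadratic formula for a cut. For (2.2) and (2.3), write $x=\mathbf 1_U-\mathbf 1_{U^c}$. Any quadratic form $f$ with $f(\mathbf 1)=0$ satisfies $f(x)=2f(\mathbf 1_U)+2f(\mathbf 1_{U^c})$. Bound (2.4) follows from $A-\lambda_1vv^\top\preceq\max(\lambda_2,0)I$. In (2.3) and (2.4), the term $n$ accounts for the omitted diagonal.

### 2.3 Convex relaxation

Scale $B$ so that $|B_{ij}|\le1$. As in [10], replace the matrix $xx^\top$ by a positive semidefinite matrix with unit diagonal. We add a quadratic penalty:

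$$
\operatorname{val}(B)=\max\big\{\langle B,Y\rangle-\|Y-I\|_F^2\;:\;Y\succeq0,\ Y_{ii}=1\text{ for all }i\big\}. \tag{2.5}
$$

Without the penalty, the value can exceed $Q(B)$ by a factor of order $\log n$ [4].

### 2.4 Explicit partitions via rounding

Let $\widehat Y$ solve (2.5). Draw a centered Gaussian vector $g$ with covariance $\widehat Y$ and set $x_i=\operatorname{sign}(g_i)$, as in [16]. Grothendieck's identity gives

$$
\mathbb E\,x_ix_j=\tfrac2\pi\arcsin\widehat Y_{ij}. \tag{2.6}
$$

The penalty in (2.5) pays for the nonlinear part of the arcsine.

## 3 Theoretical results

We first state the guarantee for the relaxation, and then its consequences in two regimes.

### 3.1 The dual certificate

**Theorem 1.** *Let $B$ be symmetric with zero diagonal and $|B_{ij}|\le1$. There are a nonnegative diagonal matrix $D$ and a symmetric matrix $E$ with zero diagonal and $|E_{ij}|\le2$ such that*

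$$
D+E-B\succeq0,\qquad \operatorname{Tr}D+\tfrac14\|E\|_F^2=\operatorname{val}(B)\le\tfrac\pi2Q(B).
$$

The proof is in Section 7.1. The matrix $E$ is the price of avoiding the logarithm. In our applications its Frobenius norm is negligible.

### 3.2 Graphs far from the extremal examples

The following is the main result.

**Theorem 2.** *For every $\varepsilon>0$ there are $c>0$ and $n_0$ with the following property. If $G$ has $n\ge n_0$ vertices and is $\varepsilon$-far from $\mathcal C$, then*

$$
Q_\theta(G)\ge c\,n^{5/4}\qquad\text{for every }\theta\in\mathbb R^n\text{ with }|\theta|^2\le n .
$$

The proof is in Section 7.2. No assumption is made on the degrees or on the smallest $|\theta_i|$.

In the next three statements, $c>0$ depends only on $\varepsilon$, and $n$ is sufficiently large in terms of $\varepsilon$.

**Corollary 1.** *If $G$ is $\varepsilon$-far from every disjoint union of cliques, then $\operatorname{sp}(G)\ge c\,n^{5/4}$ and $\lambda_n\le-c\,n^{1/4}$.*

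**Corollary 2.** *If $G$ is $\varepsilon$-far from every Turán graph, then $\operatorname{disc}^+(G)\ge c\,n^{5/4}$. If $G$ is also regular, then $\lambda_2\ge c\,n^{1/4}$.*

**Corollary 3.** *If $G$ is $\varepsilon$-far from $\mathcal C$, then $q^*(G)\ge c\,n^{-3/4}$ and $\lambda_2\ge c\,n^{1/4}$.*

These are derived in Section 7.3. Corollaries 1 and 2 establish the conjectures of [20].

Corollary 3 uses nonconstant degree corrections. Graphs in $\mathcal C$ have modularity zero (see [19]), and by Smith's theorem [21] they are exactly the graphs with $\lambda_2\le0$. The corollary is a stability statement for both facts.

### 3.3 Graphs of density below one half

When the density is bounded away from $1/2$ from below, the exponent improves and the bound is non-asymptotic.

**Theorem 3.** *Let $\varepsilon>0$. If $G$ has average degree $d\ge1$ and density $p\le\frac12-\varepsilon$, then*

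$$
\operatorname{disc}^+(G)\ge10^{-4}\varepsilon^2\,d^{1/3}n .
$$

The proof is in Section 7.4. For comparison, [20] proves $\Omega(d^{1/2}n)$ for $d\le n^{2/3}$, then $\Omega(n^2/d)$ up to $d=n^{4/5}$, and $\Omega(d^{1/4}n/\log n)$ beyond that. Theorem 3 improves these bounds whenever $d\gg n^{3/4}$.

## 4 Examples

Two known constructions show that the exponents cannot be raised.

### 4.1 Equiangular lines

This example is de Caen's [12], and it is used for the same purpose in [20]. For $k$ a power of $4$, there are $k/2$ orthonormal bases of $\mathbb R^k$ such that vectors from different bases have inner product $\pm k^{-1/2}$ [7]. Let $\Gamma$ be the Gram matrix of these $n=k^2/2$ vectors. Let $P_0$ be the block diagonal matrix with an all-ones block for each basis.

The matrix $P=\sqrt k\,\Gamma+P_0$ is positive semidefinite. It has diagonal $\sqrt k+1$, off-diagonal entries $\pm1$, and operator norm $O(n^{3/4})$. After conjugating by a suitable diagonal sign matrix, we may assume $\mathbf 1^\top P\mathbf 1\le\operatorname{Tr}P$. Then $A=\frac12(J-P+\sqrt k\,I)$ is an adjacency matrix with $p\ge\frac12$, and

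$$
A-\tfrac12J\preceq\tfrac{\sqrt k}2I,\qquad \|A-\tfrac12J\|=O(n^{3/4}).
$$

By the second relation, $G$ is quasirandom and has $\Omega(n^4)$ induced pairs of disjoint edges [11]. Hence $G$ is $\Omega(1)$-far from $\mathcal C$, and $\overline G$ is $\Omega(1)$-far from disjoint unions of cliques.

By the first relation, $\lambda_2(G)$ and $-\lambda_n(\overline G)$ are $O(n^{1/4})$, while $\operatorname{disc}^+(G)$ and $\operatorname{sp}(\overline G)$ are $O(n^{5/4})$. Moreover,

$$
x^\top\Big(A-\frac{\mathbf d\mathbf d^\top}{2m}\Big)x=\min_s\,(x-s\mathbf 1)^\top A(x-s\mathbf 1)\le\tfrac{\sqrt k}2|x|^2,
$$

so $q^*(G)=O(n^{-3/4})$.

### 4.2 Maximal arcs

Let $q\ge8$ be a power of $2$ and let $h=q/4$. Denniston [13] constructed a set of $(h-1)q+h$ points in $\mathrm{PG}(2,q)$ that meets each line in $0$ or $h$ points. The nonzero vectors representing these points define a Cayley graph on $\mathbb F_q^3$. It has density $\frac14+o(1)$ and $\lambda_2=q-h<n^{1/3}$.

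In a regular graph, $A-p(J-I)$ annihilates $\mathbf 1$ and has eigenvalues $\lambda_i+p$ on $\mathbf 1^\perp$. Therefore

$$
\operatorname{disc}^+(G)\le(\lambda_2+1)n/2. \tag{4.1}
$$

So Theorem 3 has the right order at density $1/4$.

## 5 Related work

Räty, Sudakov and Tomon [20] developed the semidefinite approach to positive discrepancy and posed the conjectures considered here. For regular graphs of density at most $1/2$, eigenvalue bounds were proved in [5, 6, 17]. These include $\lambda_2=\Omega(d^{1/3})$ when the density is bounded away from $1/2$. Theorem 3 is the discrepancy version of that bound. The positivity of the entrywise cube in its proof is the classical Krein condition for strongly regular graphs.

The closest results to Theorem 2 are those of Zhang [22] and of Jin, Milojević, Tomon and Zhang [18]. Zhang proved $\lambda_2\ge n^{1/4-o(1)}$ for regular graphs far from Turán graphs, and $\operatorname{sp}(G)\ge n^{1.01}$ for graphs far from unions of cliques. The paper [18] proves $|\lambda_n|\ge n^{1/4-o(1)}$ for the latter class. Semidefinite duality and the rounding of Charikar and Wirth [9] turn this into $\operatorname{sp}(G)\ge n^{5/4-o(1)}$. We know of no earlier bound of the conjectured order.

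Two ideas in our proof come from [18, 22]. The first is to use $A\circ A=A$ on products of eigenvectors; Lemma 2 is a form of their recursion. The second is to pass from approximate low rank to a forbidden induced subgraph.

The new spectral ingredient is Lemma 3. The earlier recursion squares the scale at every step, so it can overshoot the range in which a contradiction is available. We multiply by one fixed factor at a time, and track individual rows in place of traces.

Linearizing the arcsine for small inner products is standard in extremal MaxCut problems [8, 20]. The penalty in (2.5) builds this into the optimization, so that duality can be applied. Our final editing step is a version of pivot clustering [1].

## 6 Discussion and future work

We have determined the order of the smallest surplus, positive discrepancy and modularity of graphs that are far from the extremal examples. A single relaxation covers all three problems, since they differ only in the rank-one correction.

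Theorem 2 treats $\varepsilon$ as fixed, and we have not optimized the dependence on it. A version with polynomially small $\varepsilon$ would bear on the conjecture of Alon, Bollobás, Krivelevich and Sudakov [3] on cuts in $H$-free graphs, which this paper does not address. We also do not know whether Theorem 3 is tight throughout the range $n^{3/4}\ll d\ll n$.

## 7 Proofs

This section proves Theorems 1–3 and the corollaries. Two standard matrix facts, Lemmas 4 and 5, are recorded in the appendix.

### 7.1 Proof of Theorem 1

For $|y|\le1$ we have $|\arcsin y-y|\le(\frac\pi2-1)|y|^3\le y^2$. By (2.6),

$$
Q(B)\ge\frac2\pi\sum_{i\ne j}B_{ij}\arcsin\widehat Y_{ij}\ge\frac2\pi\operatorname{val}(B).
$$

Set $E=2(\widehat Y-I)$. This matrix has zero diagonal and entries in $[-2,2]$. The gradient of the objective at $\widehat Y$ is $B-E$, so $\widehat Y$ also maximizes $\langle B-E,Y\rangle$ over the feasible set.

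This linear semidefinite program is strictly feasible at $Y=I$. Strong duality therefore gives a diagonal matrix $D\succeq B-E$ with

$$
\operatorname{Tr}D=\langle B-E,\widehat Y\rangle=\langle B,\widehat Y\rangle-2\|\widehat Y-I\|_F^2=\operatorname{val}(B)-\tfrac14\|E\|_F^2 .
$$

Finally, $D$ is the diagonal of the positive semidefinite matrix $D+E-B$, so it is nonnegative. ∎

### 7.2 Proof of Theorem 2

Consider any sequence of graphs and vectors with $n\to\infty$, $|\theta|^2\le n$ and $Q_\theta(G)=o(n^{5/4})$. It suffices to show that $G$ is within $o(n^2)$ edits of $\mathcal C$.

#### Step 1: a certificate with small diagonal

Fix $\delta\in(0,\frac14)$ and put $K=1/\delta$. Discard the at most $\delta n$ vertices with $\theta_i^2>K$. On the remaining vertices the entries of $B_\theta$ are at most $2K$ in absolute value.

Apply Theorem 1 to $B_\theta/(2K)$ and scale back. We obtain $D$ and $E$ with $|E_{ij}|\le4K$ and $\operatorname{Tr}D+\|E\|_F^2=o(n^{5/4})$. Discard also the at most $\delta n$ vertices with $D_{ii}>\operatorname{Tr}D/(\delta n)$.

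Isolating all discarded vertices costs at most $2\delta n^2$ edits. Since $\delta$ is arbitrary, it is enough to prove that the remaining induced subgraph is within $o(n^2)$ edits of $\mathcal C$. From now on, $G$ and $n$ refer to this subgraph, and all matrices and vectors are restricted to it.

Write $\Theta=\operatorname{diag}(\theta)$. There is a sequence $\ell\to\infty$ with $\ell=o(n^{1/4})$ such that

$$
M:=\theta\theta^\top-A+(D-\Theta^2)+E\succeq0,\qquad M_{ii}=D_{ii}\le\ell,\qquad\|E\|_F^2\le n\ell. \tag{7.1}
$$

Set $C_1=14K$ and $C_2=37K^2$. The off-diagonal entries of $M$ are at most $6K$ in absolute value. For large $n$ it follows that

$$
(M^2)_{ii}\le C_2n\quad\text{for all }i. \tag{7.2}
$$

All statements below are for sufficiently large $n$.

#### Step 2: multiplying factors

Call a matrix $F$ with $n$ rows *dominated* if $FF^\top\preceq M$. Every row of a dominated matrix satisfies $|F_i|^2\le\ell$. The next lemma says that row lengths of dominated matrices can be multiplied, up to a small error.

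**Lemma 1.** *Let $F$ and $F'$ be dominated, with $r$ and $r'$ columns. There are a dominated matrix $H$ with $rr'$ columns and numbers $\rho_i\ge0$ such that*

$$
|F_i|^2|F'_i|^2\le C_1\big(|H_i|^2+1+\rho_i\big)\ \text{ for all }i,\qquad \sum_i\rho_i\le\ell^2rr'+\frac n\ell .
$$

*Proof.* Consider

$$
R=(M-\theta\theta^\top)\circ(M-\theta\theta^\top)+(M-\theta\theta^\top).
$$

Its diagonal entries are at most $2\ell^2$. Since $A_{ij}^2=A_{ij}$, its off-diagonal entries are $E_{ij}(E_{ij}-2A_{ij}+1)$. These are at most $5K|E_{ij}|$ in absolute value.

Let $W$ be the positive semidefinite part of the matrix obtained from $R$ by zeroing the diagonal. Then

$$
R\preceq N:=2\ell^2I+W,\qquad \|W\|_F\le5K\sqrt{n\ell}.
$$

Expanding the definition of $R$ gives

$$
M\circ M=R+2\Theta M\Theta+\theta\theta^\top-M-(\theta\circ\theta)(\theta\circ\theta)^\top\preceq2\Theta M\Theta+\theta\theta^\top+N. \tag{7.3}
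$$

Let $X$ be the matrix with rows $F_i\otimes F_i'$. It has $q=rr'$ columns. By Lemma 4,

$$
XX^\top=(FF^\top)\circ(F'F'^\top)\preceq M\circ M.
$$

By (7.3), we may apply Lemma 5 with the block matrix $[\sqrt2\,\Theta M^{1/2},\ \theta,\ N^{1/2}]$. This yields matrices $V_1,V_2,V_3$, each with $q$ columns and operator norm at most $1$, such that

$$
X=\sqrt2\,\Theta M^{1/2}V_1+\theta V_2+N^{1/2}V_3 .
$$

The matrix $H=M^{1/2}V_1$ is dominated. With $Z=N^{1/2}V_3$, we have

$$
|F_i|^2|F'_i|^2=|X_i|^2\le6K|H_i|^2+3K+3|Z_i|^2 .
$$

Since $\|V_3\|_F^2\le q$ and $\|V_3V_3^\top\|_F\le\sqrt q$,

$$
3\|Z\|_F^2=3\langle N,V_3V_3^\top\rangle\le6\ell^2q+15K\sqrt{qn\ell}\le C_1\Big(\ell^2q+\frac n\ell\Big).
$$

The last step uses $2\sqrt{qn\ell}\le\ell^2q+n/\ell$. Take $\rho_i=3|Z_i|^2/C_1$. ∎

#### Step 3: the certificate has approximately bounded rank

Let $(\mu_k,v_k)$ be orthonormal eigenpairs of $M$. For $T>0$, put

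$$
S(T)=\sum_{\mu_k\ge T}\mu_k .
$$

Let $F(T)$ be the matrix with columns $\sqrt{\mu_k}\,v_k$ for $\mu_k\ge T$, and let $r(T)$ be its number of columns. This matrix is dominated. Using (7.2), we have

$$
\sum_i|F(T)_i|^2=S(T),\qquad |F(T)_i|^2\le\frac{C_2n}T,\qquad r(T)\le\min\Big(\frac{S(T)}T,\frac{C_2n^2}{T^2}\Big). \tag{7.4}
$$

**Lemma 2.** *For $T_0=\ell\sqrt{2C_1n}$, we have $S(T_0)\le n\sqrt{6C_1\ell}$.*

*Proof.* Write $S=S(T_0)$, which we may assume is positive. Apply Lemma 1 with $F=F'=F(T_0)$ and sum over $i$. By Cauchy–Schwarz and (7.4),

$$
\frac{S^2}n\le\sum_i|F_i|^4\le C_1\Big(n\ell+n+\frac{\ell^2S^2}{T_0^2}+\frac n\ell\Big)\le3C_1n\ell+\frac{S^2}{2n}.
$$

Rearranging gives the claim. ∎

**Lemma 3.** *There is $t_0$, depending only on $K$, such that $S(n/t)\le nt^{9/10}$ whenever $t_0\le t\le\ell^{5/9}$.*

*Proof.* Put $\sigma=t^{9/10}/(6C_1)$. Since $\frac9{10}\cdot\frac94>2$, we can choose $t_0$ so that $\sigma\ge2$ and $C_2t^2\le\sigma^{9/4}$ for all $t\ge t_0$.

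Suppose that $S(n/t)>nt^{9/10}$, and let $F=F(n/t)$. By (7.4), $F$ has $r\le\sigma^{9/4}$ columns and $|F_i|^2\le C_2t$ for all $i$. Define

$$
U_1=\{i:|F_i|^2\ge t^{9/10}/2\}=\{i:|F_i|^2\ge3C_1\sigma\}.
$$

The rows outside $U_1$ contribute at most $nt^{9/10}/2$ to $S(n/t)$. Hence

$$
|U_1|\ge\frac{nt^{-1/10}}{2C_2}\ge\frac{n\ell^{-1/18}}{2C_2}. \tag{7.5}
$$

We construct sets $U_1\supseteq U_2\supseteq\cdots$ and dominated matrices $F^{(j)}$ with $r^j$ columns such that

$$
|F^{(j)}_i|^2\ge\sigma^j\quad\text{for all }i\in U_j. \tag{7.6}
$$

Start with $F^{(1)}=F$. Given $F^{(j)}$, apply Lemma 1 to $F^{(j)}$ and $F$. Set

$$
F^{(j+1)}=H,\qquad U_{j+1}=\{i\in U_j:\rho_i\le\sigma^{j+1}\}.
$$

For $i\in U_{j+1}$, the lemma gives $3\sigma^{j+1}\le|H_i|^2+1+\sigma^{j+1}$. So (7.6) holds for $j+1$. By Markov's inequality,

$$
|U_j\setminus U_{j+1}|\le\frac{\ell^2r^{j+1}+n/\ell}{\sigma^{j+1}}\le\ell^2\sigma^{5(j+1)/4}+\frac n{\ell\sigma^{j+1}} .
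$$

Let $j_*$ be the least integer with $\sigma^{j_*}>\ell$. Since $\sigma\le t^{9/10}\le\ell^{1/2}$, we have $\sigma^{j_*}\le\ell^{3/2}$. Summing the two geometric series and using $\ell^4\le n$ gives

$$
|U_1\setminus U_{j_*}|\le2\ell^{2+15/8}+\frac n\ell\le3n\ell^{-1/8}.
$$

For large $n$ this is smaller than the bound in (7.5), uniformly in $t$. So there is some $i\in U_{j_*}$, and it satisfies $|F_i^{(j_*)}|^2>\ell$. This is impossible for a dominated matrix. ∎

Now fix $t\ge t_0$, and split the eigenvalues below $n/t$ into three ranges.

- Those below $T_0$ have sum of squares at most $T_0\operatorname{Tr}M=O(\ell^2n^{3/2})=o(n^2)$. This is where $\ell=o(n^{1/4})$ is used in full.
- Those in $[T_0,n\ell^{-5/9})$ have sum of squares at most $n\ell^{-5/9}S(T_0)=O(n^2\ell^{-1/18})=o(n^2)$, by Lemma 2.
- The others are grouped dyadically. By Lemma 3, their sum of squares is at most

$$
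\sum_{j\ge0}\frac n{2^jt}\cdot n(2^{j+1}t)^{9/10}\le30n^2t^{-1/10}.
$$

Thus $F=F(n/t)$ satisfies $\|M-FF^\top\|_F^2\le(30t^{-1/10}+o(1))n^2$. By (7.1), we also have $\|D-\Theta^2+E\|_F=o(n)$. Consequently, for every $\gamma>0$ there is a constant $t$ such that, for large $n$,

$$
\|A-(\theta\theta^\top-FF^\top)\|_F\le\gamma n. \tag{7.7}
$$

#### Step 4: clustering the rows

By (7.4), the points $(\theta_i,F_i)$ lie in a ball whose radius and dimension are bounded independently of $n$. Cover this ball by sets of sufficiently small diameter. This partitions $[n]$ into at most $k=k(\gamma,K)$ cells, such that $\theta_i\theta_j-\langle F_i,F_j\rangle$ varies by at most $\gamma$ on each product of two cells.

Let $u_i$ be the indicator vector of the cell containing $i$, divided by the size of that cell. Put $\widehat A_{ij}=u_i^\top Au_j\in[0,1]$. The matrix $\widehat A$ is the block-constant matrix nearest to $A$ in Frobenius norm. So (7.7) gives $\|A-\widehat A\|_F\le2\gamma n$.

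Call a pair $(i,j)$ *bad* if $|A_{ij}-\widehat A_{ij}|>0.01$. Call a vertex *bad* if its cell has fewer than $\gamma n/k$ elements. There are at most $4\cdot10^4\gamma^2n^2$ bad pairs and at most $\gamma n$ bad vertices.

An *obstruction* is a quadruple $(i,j,h,w)$ of distinct vertices in which $ij$ and $hw$ are edges, while $ih$ and $jh$ are not. We claim that every obstruction contains a bad vertex or a bad pair.

Suppose one does not. Set $y=u_i+u_j$ and $y'=u_h+\frac12u_w$. Then

$$
y^\top Ay\ge1.98,\qquad y'^\top Ay'\ge0.99,\qquad 0\le y^\top Ay'\le1.02 .
$$

Choose $a,b$ with $a^2+b^2=1$ such that $z=ay+by'$ is orthogonal to $\theta$. Since $2.04|ab|\le1.53a^2+0.68b^2$, we obtain $z^\top Az\ge0.3$.

On the other hand, $|z|^2\le16k/(\gamma n)$. Hence (7.1) gives

$$
z^\top Az\le z^\top(D+E)z\le(\ell+\sqrt{n\ell})\,|z|^2=o(1).
$$

This contradiction proves the claim. There are therefore $O(\gamma+\gamma^2)n^4$ obstructions, with an absolute implied constant. As $\gamma$ is arbitrary, their number is $o(n^4)$.

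#### Step 5: editing the graph

Fix $\beta>0$, and let $V'$ be the set of vertices of degree at least $\beta n$ in $G$. Isolating all other vertices costs at most $\beta n^2$ edits.

Suppose that a triple in $V'$ spans exactly one edge $ij$ and has third vertex $h$. Every neighbor of $h$ in $G$ completes the triple to an obstruction. So there are only $\tau=o(n^3)$ such triples. They are exactly the induced two-edge paths in the complement $G'$ of $G[V']$.

We edit $G'$ into a disjoint union of cliques. While the current graph has at least $\beta n^2$ edges, at least $\beta n$ of its vertices have degree at least $\beta n$. One of these, say $v$, lies in at most $3\tau/(\beta n)$ induced two-edge paths.

Turn the closed neighborhood of $v$ into a clique component and set it aside. Each edit corresponds to a distinct induced two-edge path containing $v$. The remaining graph is still an induced subgraph of $G'$, so the step can be repeated.

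There are at most $1/\beta$ rounds. Afterwards, delete the fewer than $\beta n^2$ edges of the remaining graph. Taking complements, we have moved $G$ into $\mathcal C$ with at most

$$
2\beta n^2+\frac{3\tau}{\beta^2n}=(2\beta+o(1))n^2
$$

edits. Since $\beta$ is arbitrary, the theorem follows. ∎

### 7.3 Proofs of the corollaries

**Proof of Corollary 1.** Suppose that a sequence of $\varepsilon$-far graphs has $\operatorname{sp}(G)=o(n^{5/4})$. Apply Theorem 2 to $\overline G$, using (2.1). Then $G$ is within $o(n^2)$ edits of a graph $G_0$ of the following form: a set $V_0$ of vertices is adjacent to all other vertices, and the rest is a disjoint union of cliques.

For large $n$, the graph $G_0$ is $(\varepsilon/2)$-far from disjoint unions of cliques. Therefore $|V_0|\ge\varepsilon n/2$, since otherwise we could isolate $V_0$. Also, at least $\varepsilon n/2$ vertices lie outside both $V_0$ and the largest of the remaining cliques, since otherwise we could complete the graph.

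It follows that the cliques can be divided into two groups, with vertex sets $X$ and $Y$, each of size at least $\varepsilon n/8$. Indeed, take $X$ to be the largest clique if it is that large. Otherwise add cliques to $X$ until its size first reaches $\varepsilon n/8$.

Let $A_0$ be the adjacency matrix of $G_0$, and put

$$
z=\frac{\varepsilon n}8\Big(\frac{\mathbf 1_X}{|X|}+\frac{\mathbf 1_Y}{|Y|}-\frac{\mathbf 1_{V_0}}{|V_0|}\Big)\in[-1,1]^n .
$$

Then $z^\top A_0z\le(\varepsilon n/8)^2(3-4)$. Hence

$$
4\operatorname{sp}(G)\ge-z^\top Az\ge\varepsilon^2n^2/64-o(n^2),
$$

a contradiction. The eigenvalue bound follows from $\operatorname{sp}(G)\le|\lambda_n|n/4$. ∎

**Proof of Corollary 2.** Suppose that a sequence of $\varepsilon$-far graphs has $\operatorname{disc}^+(G)=o(n^{5/4})$. Put $f(x)=x^\top(A-p(J-I))x$. For every sign vector $x$, (2.2) gives

$$
x^\top B_{\mathbf 1}x=f(x)-(1-p)\big((\mathbf 1^\top x)^2-n\big)\le8\operatorname{disc}^+(G)+n .
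$$

By (2.1) and Corollary 1, $G$ is within $o(n^2)$ edits of a complete multipartite graph. Write its part sizes as $a_kn$, and set

$$
s=\sum_ka_k^2=1-p+o(1),\qquad \nu=\sum_ka_k(a_k-s)^2=\sum_ka_k^3-s^2 .
$$

Let $x\in[0,1]^n$ equal $1-\nu a_k$ on the $k$-th part. Then

$$
\frac{f(x)}{n^2}=s(1-\nu s)^2-\sum_ka_k^2(1-\nu a_k)^2+o(1)=\nu^2\Big(2+s^3-\sum_ka_k^4\Big)+o(1)\ge\nu^2-o(1).
$$

Since $f\le2\operatorname{disc}^+(G)$ on $[0,1]^n$, we conclude that $\nu\to0$.

Pass to a subsequence on which $s\to s_0$. If $s_0=0$, then $G$ is within $o(n^2)$ edits of the complete graph. If $s_0>0$, the parts with $|a_k-s|\le\nu^{1/4}$ cover all but at most $\sqrt\nu\,n$ vertices. There are at most $2/s_0$ such parts, and each has size $(s_0+o(1))n$. Moving $o(n)$ vertices then produces a Turán graph.

Both cases contradict the assumption. The statement for regular graphs follows from (4.1). ∎

**Proof of Corollary 3.** Combine Theorem 2 with (2.3) and (2.4), and use $4m\le2n^2$. ∎

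### 7.4 Proof of Theorem 3

Write $\operatorname{disc}^+(G)=\ell n$, $B=A-p(J-I)$ and $f(x)=x^\top Bx$. By (2.2) and Theorem 1, there is a matrix $M=D+E-B\succeq0$ with

$$
\operatorname{Tr}D\le13\ell n,\qquad\|E\|_F^2\le52\ell n,\qquad|E_{ij}|\le2 .
$$

Put $\delta=\sqrt\varepsilon/4$ and $W=\{i:D_{ii}>13\ell/\delta\}$, so that $|W|\le\delta n$. Let $U=[n]\setminus W$. The matrix $M\circ M\circ M$ is positive semidefinite. Evaluating its quadratic form at $\mathbf 1_U$ gives

$$
\underbrace{\sum_{i\ne j\in U}B_{ij}^3}_{S_1}\le\underbrace{\sum_{i\in U}D_{ii}^3}_{S_2}+\underbrace{\sum_{i\ne j\in U}\big((E_{ij}-B_{ij})^3+B_{ij}^3\big)}_{S_3}. \tag{7.8}
$$

**Lower bound for $S_1$.** Both values $b\in\{1-p,-p\}$ satisfy

$$
b^3=\kappa b+p(1-p)(1-2p),\qquad\text{where }\kappa=1-3p(1-p)\in(0,1].
$$

Moreover, $|U|(|U|-1)\ge(1-2\delta)n(n-1)\ge n(n-1)/2$ and $(1-p)(1-2p)\ge\varepsilon$. Since $d=p(n-1)$, it follows that

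$$
S_1\ge\kappa f(\mathbf 1_U)+\tfrac12\varepsilon dn .
$$

To bound $f(\mathbf 1_U)$, use $f(\mathbf 1)=0$ and the parallelogram identity:

$$
f(\mathbf 1_U)=2f(\mathbf 1_W)-4f\big(\tfrac12(\mathbf 1+\mathbf 1_W)\big).
$$

We have $f(\mathbf 1_W)\ge-p|W|(|W|-1)\ge-\delta^2dn$, and $f\le2\ell n$ on $[0,1]^n$. Hence $f(\mathbf 1_U)\ge-2\delta^2dn-8\ell n$, and

$$
S_1\ge\tfrac38\varepsilon dn-8\ell n .
$$

**Upper bound for $S_2$.** By the definition of $U$, we have $S_2\le n(52\ell/\sqrt\varepsilon)^3$.

**Upper bound for $S_3$.** Since $|B_{ij}|\le1$ and $|E_{ij}|\le2$, each summand is at most $3|B_{ij}||E_{ij}|+5E_{ij}^2$. Also $\|B\|_F^2\le dn$. By Cauchy–Schwarz,

$$
S_3\le22n\sqrt{d\ell}+260\ell n .
$$

**Combining the bounds.** Substituting into (7.8) and dividing by $n$ gives

$$
\tfrac38\varepsilon d\le52^3\varepsilon^{-3/2}\ell^3+22\sqrt{d\ell}+268\ell .
$$

Suppose that $\ell<10^{-4}\varepsilon^2d^{1/3}$. As $d\ge1$ and $\varepsilon<1$, the right side is then at most $(10^{-6}+0.22+0.03)\varepsilon d$. This is less than $\frac38\varepsilon d$, a contradiction. ∎

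## Appendix A. Supporting lemmas

**Lemma 4.** *If $0\preceq P\preceq M$ and $0\preceq P'\preceq M$, then $P\circ P'\preceq M\circ M$.*

*Proof.* The difference equals $(M-P)\circ M+P\circ(M-P')$. Both terms are positive semidefinite by the Schur product theorem. ∎

**Lemma 5 (Douglas factorization).** *If $XX^\top\preceq LL^\top$, then $X=LV$ for some matrix $V$ of operator norm at most $1$.*

*Proof.* The hypothesis gives $\ker L^\top\subseteq\ker X^\top$, so the range of $X$ lies in the range of $L$. Take $V=L^+X$, where $L^+$ is the pseudoinverse. Then $LV=X$ and $VV^\top\preceq(L^+L)(L^+L)^\top\preceq I$. ∎
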